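\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem*{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\remark}{\medskip\noindent\textsc{Remark.}\ }
\renewcommand{\P}{\mathbf P}
\newcommand{\E}{\mathbf E}
\newcommand{\Ph}{\widehat{\mathbf P}}
\newcommand{\Eh}{\widehat{\mathbf E}}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\one}{\mathbf 1}

\title{Biggins' Criterion for Directed Polymers\\ on Every Transitive Graph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the phase transition of the directed polymer martingale is sharp
on every transitive graph and every group, and that Biggins' entropy condition
for branching random walk locates it. When the volume growth is
superpolynomial, the martingale limit vanishes at the critical point.
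\end{abstract}

{\renewcommand{\thefootnote}{}
\footnotetext{\emph{Mathematics Subject Classification.} Primary 60K37;
secondary 60J80, 60B15, 82B44.}
\footnotetext{\emph{Key words and phrases.} Directed polymer, size-biasing,
entropy, sharp phase transition.}}

Let $p(x,y)$ be the transition probabilities of a Markov chain on a countable
set $V$. Assume that each $p(x,\cdot)$ has finite support, that
$\sum_x p(x,y)=1$ for every $y$, and that $p$ is invariant under a group acting
transitively on $V$. This covers simple random walk on a locally finite
transitive graph. It also covers every random walk on a group with finitely
supported steps, symmetric or not. Write $p_n$ for the $n$-step probabilities
and fix $o\in V$. Call the walk \textbf{fast} if $\max_x p_n(o,x)$ decays faster
than every power of $n$, and \textbf{slow} otherwise. Simple random walk on a
connected transitive graph is slow exactly when the graph has polynomial volume
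growth; see Woess (2000).

Let $\omega$ be a nonconstant real random variable with
$\lambda(\beta):=\log\E[e^{\beta\omega}]<\infty$ for all $\beta\ge0$. Give the
sites $(k,x)$, where $k\ge1$ and $x\in V$, independent weights $\zeta_{k,x}$
distributed as $\zeta:=e^{\beta\omega-\lambda(\beta)}$. A path
$(x_k,\dots,x_l)$ has weight $\prod_{j=k+1}^l p(x_{j-1},x_j)\zeta_{j,x_j}$. Let
$K_{k,l}(x,y)$ be the total weight of the paths from $(k,x)$ to $(l,y)$, and put
\[
w_n(x):=K_{0,n}(o,x),\qquad W_n:=\sum_x w_n(x).
\]
Then $W_n$, the normalized partition function of the \textbf{directed polymer},
is a positive martingale of mean $1$. Denote its a.s.\ limit by $W$. Define
\[
h_n:=\E\Big[\sum_x w_n(x)\log w_n(x)\Big],\qquad
\beta_c:=\inf\{\beta\ge0: h_n>0\text{ for some }n\}\in[0,\infty].
\]

Suppose for a moment that paths never meet again once they have separated, as
happens on a free group when the steps are generators and never their inverses.
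Then $W_n$ is the additive martingale of a branching random walk, and by Kahane
and Peyri\`ere (1976) or Biggins (1977), $W>0$ if and only if $h_1<0$. In
general, the numbers $-\log w_n(x)$ can be used as the displacements of a
branching random walk, one for each $n$, and Biggins' condition for that walk is
$h_n<0$. These branching random walks ignore most of the dependence in the
polymer. Nevertheless, together they decide its behavior.

\begin{theorem}
For $\beta\ne\beta_c$, each of the following conditions implies all the others:
\begin{enumerate}\itemsep0pt
\item[\rm(i)] $W>0$ a.s.;
\item[\rm(ii)] $\E[W]=1$;
\item[\rm(iii)] $\sup_n\E[W_n^q]<\infty$ for some $q>1$;
\item[\rm(iv)] $n^{-1}\log W_n\to0$ a.s.;
\item[\rm(v)] $h_n\le0$ for all $n$, that is, $\beta<\beta_c$.
\end{enumerate}
When they fail, $\limsup n^{-1}\log W_n<0$ a.s.
If the walk is fast and $\beta=\beta_c<\infty$, then $W=0$ a.s.
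If the walk has positive entropy, meaning that
$\lim -n^{-1}\sum_x p_n(o,x)\log p_n(o,x)>0$, then for every $\beta\ge0$,
condition {\rm(i)} holds if and only if $\lim h_n/n<0$.
\end{theorem}

\remark Condition (i) is called weak disorder, and the failure of (iv) is called
very strong disorder. Carmona and Hu (2006) and Comets and Yoshida (2006)
conjectured that on $\mathbb Z^d$ no interval of $\beta$ separates the two.
Junk and Lacoin (2024, 2025b) proved this for all walks on $\mathbb Z^d$ whose
steps have a moment of some positive order. They also showed that it can fail
for heavier tails. Their proof uses the fact that a favorable region can be
reached at polynomial cost, which is special to polynomial growth. For general
graphs, Cosco, Seroussi and Zeitouni (2021) give sufficient conditions for each
phase. We know of no earlier proof of sharpness for groups of superpolynomial
growth, apart from the case of branching random walk. The main difficulty comes
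from fast walks of zero entropy, such as simple random walk on the lamplighter
group over $\mathbb Z$ or on a group of intermediate growth.

\remark For simple random walk on $\mathbb Z^d$, $d\ge3$, Junk and Lacoin proved
that $W>0$ at $\beta_c$. The theorem shows that the opposite holds on every
transitive graph of superpolynomial growth, just as Biggins' inequality must be
strict on a tree. For slow walks, our proof gives $W>0$ at $\beta_c$ whenever
$\beta_c$ exceeds the threshold for $L^2$-boundedness. It does not decide what
happens at $\beta_c$ if the two are equal and positive.

\medskip
The work lies in showing that (v) implies (iii), and in the assertion about
$\beta_c$. We use the change of measure with a distinguished ray of Lyons,
Pemantle and Peres (1995) and Lyons (1997), which Birkner (2004) applied to
polymers. Several other ingredients have known models. That (iv) implies (v) is
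the argument of Comets and Vargas (2006). Lemma~2 is a quantitative form of
results of Junk (2022) and Junk and Lacoin (2025a). Lemma~3 is the fractional
moment criterion of Derrida, Giacomin, Lacoin and Toninelli (2009). For slow
walks, we follow the strategy of Junk and Lacoin (2024). The use of entropy
increments at the end is in the spirit of Kaimanovich and Vershik (1983).

The new mechanism is the one for fast walks. By Lemma~1, any increase of $\beta$
multiplies the weight collected along the ray by a power of the inverse heat
kernel, unless that weight is already very small. So each time the weight
recovers, it earns a bonus proportional to the entropy spent in the meantime.
Below $\beta_c$, these bonuses cannot produce a positive drift. This makes
recoveries rare enough for Lemma~3 to apply.

\medskip\noindent\emph{Proof of the theorem.}
We may take $\beta>0$. Positive constants $c$ and $C$ may change from line to
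line. They may depend on the walk, the law of $\omega$, and the values of $\beta$
under discussion. Let $\F_n$ be the $\sigma$-field of the weights up to time
$n$. Put $v:=\operatorname{Var}\zeta$ and $(wP)(y):=\sum_x w(x)p(x,y)$. Since
$p$ is doubly stochastic, $P$ is a contraction of $\ell^2$ and of $\ell^\infty$.
With $Q_k:=\|w_kP\|_2^2$, we have $\E[(W_{k+1}-W_k)^2\mid\F_k]=vQ_k$. Put also
$u_j:=\sum_x p_j(o,x)^2$. Expanding in the orthogonal products of the variables
$\zeta_{k,x}-1$ gives
\begin{equation}\label{L2}
\E[W_n^2]\le\sum_{m\ge0}\Big(v\sum_{j\ge1}u_j\Big)^m .
\end{equation}

Let $\beta<\beta'$, and mark with a prime whatever refers to $\beta'$. As
functions of $\omega$, the weights $\zeta$ and $\zeta'$ are increasing and have
the same mean, and $\zeta'-\zeta$ changes sign once, from negative to positive.
Hence $\zeta'$ dominates $\zeta$ in the convex order. By Strassen (1965), they
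can be coupled so that $\E[\zeta'\mid\zeta]=\zeta$. We use independent copies of
this coupling at all sites. Then $w_n(x)$ is a conditional expectation of
$w_n'(x)$, so $h_n$ and $\E[W_n^q]$, $q\ge1$, are nondecreasing in $\beta$. In
particular, the two forms of (v) agree for $\beta\ne\beta_c$. Also $v<v'$,
because $\log(1+v)=\lambda(2\beta)-2\lambda(\beta)$ and $\lambda$ is strictly
convex.

Uniform integrability takes us from (iii) to (ii). Since $\{W>0\}$ is a tail
event, (ii) gives (i), which gives (iv). Suppose that $h_n>0$ for some $n$. The
function $\varphi(s):=\sum_x\E[w_n(x)^s]$ has $\varphi(1)=1$ and
$\varphi'(1)=h_n$, so $\varphi(s)<1$ for some $s\in(0,1)$. Subadditivity of
$t\mapsto t^s$ gives $\E[W_{jn}^s]\le\varphi(s)^j$, and $\E[W_k^s]$ is
nonincreasing in $k$. By the Borel--Cantelli lemma, $W_k$ decays exponentially.
Thus (iv) implies (v), and the assertion about the failure of (v) holds.

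Now we change the measure. Under $\Ph$, let $\xi=(\xi_k)$ be the random walk
started at $o$; we call it the \textbf{spine}. Given $\xi$, the weights are
independent. Those at the sites $(k,\xi_k)$ have the size-biased law of $\zeta$,
and the others have the law of $\zeta$. Then $\Ph$ has density $W_n$ with
respect to $\P$ on $\F_n$. Given $\F_n$, the path $(\xi_0,\dots,\xi_n)$ is chosen
with probability proportional to its weight. When two values of $\beta$ are
coupled, we bias the pair $(\zeta,\zeta')$ on the spine by $\zeta'$. This gives
the measure just described for each of the two fields. Put
\[
a_{k,l}:=K_{k,l}(\xi_k,\xi_l),\qquad Y_{k,l}:=-\log p_{l-k}(\xi_k,\xi_l),
\]
and write $a_l:=a_{0,l}$, $Y_l:=Y_{0,l}$, and
\[
Y_l^*:=\max_{k\le l}Y_k,\qquad H(l):=\Eh[Y_l^*].
\]
Then $h_n=\Eh[\log a_n]$ and $a_n\le W_n$. The array $a$ is supermultiplicative.
The array $Y$ is subadditive, with $Y_{k,k+1}\le C_0$ for a constant $C_0$.
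Hence $H$ is nondecreasing and subadditive. Let $\G_k$ be generated by the
weights and the spine up to time $k$. By transitivity, the arrays after a
$(\G_k)$-stopping time are independent of the past and have the original law.
All stopping times that we restart are defined in terms of these arrays.

Splitting each path at its last meeting with the spine, we get
\begin{equation}\label{last}
W_n=\sum_{k=0}^n a_k\Lambda_{k,n},\qquad \Eh[\Lambda_{k,n}\mid\G_k]\le1,
\end{equation}
where $\Lambda_{k,n}$ is the weight of the paths from $(k,\xi_k)$ that avoid the
spine during $(k,n]$. Likewise, let $\Gamma_{k,l}$ be the weight of the paths
from $(k,\xi_k)$ to $(l,\xi_l)$ that avoid the spine in between. For
$0<\sigma\le1$, put
\[
b_l(\sigma):=\Eh[a_l^\sigma],\qquad r_l(\sigma):=\Eh[e^{-\sigma Y_l}].
\]
For $T<n$, we have
\begin{equation}\label{exc}
a_n=\sum_{k\le T<l\le n}a_k\Gamma_{k,l}\,a_{l,n},\qquad
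\Eh\big[(a_k\Gamma_{k,l}\,a_{l,n})^\sigma\big]
\le\E[\zeta^2]\,b_k(\sigma)\,r_{l-k}(\sigma)\,b_{n-l}(\sigma).
\end{equation}
The inequality holds because the three factors are independent, and Jensen's
inequality applies to the weights off the spine in $\Gamma_{k,l}$. Summing over
the positions of the spine, and using $\sum_x p_{l-k}(x,y)=1$ in the second
case, gives
\begin{equation}\label{two}
\Eh[e^{-Y_l}/a_l]\le1,\qquad \Eh[e^{Y_k-Y_l}]\le1\quad(k\le l).
\end{equation}
To use such bounds at random times, note that if $X_l\ge0$ and $\Eh[X_l]\le1$
for all $l\ge1$, then
\begin{equation}\label{sup}
\Eh\Big[\sup_{l\ge1}(\log X_l-2\log l)^+\Big]\le\Eh\Big[\sum_l l^{-2}X_l\Big]\le2.
\end{equation}

We need five lemmas.

\begin{lemma}
If $0<\beta<\beta'$, then there is $\theta\in(0,1/2]$ such that for all $n$,
\[
\Eh\big[(a_n/a_n')^{1/2}\,(a_ne^{Y_n})^\theta\big]\le1.
\]
\end{lemma}

\begin{proof}
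Fix $x$ with $p_n(o,x)>0$. Consider the martingale
$M_j:=\E[w_n(x)\mid\F_j]/p_n(o,x)$ and its analogue $M_j'$, where $\F_j$ now
includes both fields. The expectation in the lemma is the average of
$\E[(M_n')^{1/2}M_n^{1/2+\theta}]$ over $x$ with law $p_n(o,\cdot)$. The ratios
$M_j/M_{j-1}$ and $M_j'/M_{j-1}'$ have the form
\[
X=\sum_y\pi(y)\zeta_{j,y},\qquad X'=\sum_y\pi'(y)\zeta'_{j,y},
\]
where $\pi$ and $\pi'$ are $\F_{j-1}$-measurable probability vectors. So it
suffices to show that $\E[\sqrt{XX'}\,X^\theta]\le1$ for all deterministic $\pi$
and $\pi'$.

Put $s:=\|\pi\|_2^2+\|\pi'\|_2^2$. The covariance matrix of $(\zeta,\zeta')$ is
$\left(\begin{smallmatrix}v&v\\v&v'\end{smallmatrix}\right)$, which is positive
definite. Hence $\E[(X-X')^2]\ge cs$. Since $X-X'$ is a sum of independent
centered variables, $\E[(X-X')^4]\le Cs^2$. H\"older's inequality now gives
$\E|X-X'|\ge c\sqrt s$. By the Cauchy--Schwarz inequality,
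\[
1-\E\big[\sqrt{XX'}\big]=\tfrac12\E\big[(\sqrt X-\sqrt{X'})^2\big]
\ge\tfrac18\big(\E|X-X'|\big)^2\ge cs.
\]
On the other hand, $X^\theta\le1+\theta(X-1)$, and $\sqrt{XX'}$ lies between $X$
and $X'$. Therefore
\[
\E\big[\sqrt{XX'}\,(X^\theta-1)\big]
\le\theta\,\E\big[(\sqrt{XX'}-1)(X-1)\big]\le C\theta s.
\]
Any $\theta\le\min(c/C,1/2)$ will do.
\end{proof}

\begin{lemma}
Let $L\ge2$ and $0<\kappa\le1/2$. If $\Ph[W_n\le L]\ge\kappa$, then
\[
\Ph\Big[\max_{k\le n}W_k\ge t\Big]\le2t^{-\sigma}\qquad(t>0)
\]
for some $\sigma$ with $c\kappa/\log(L/\kappa)\le\sigma\le1/2$. In particular,
if $\P[W>0]>0$, then $\Eh[\sup_nW_n^\sigma]<\infty$ for some $\sigma>0$, and
{\rm(iii)} holds.
\end{lemma}

\begin{proof}
Write $m(t)$ for the probability to be bounded. Fix $t>1$. Let $\tau$ be the
first $k$ with $W_k\ge t$, or $n$ if there is none before then. Thus
$m(t)=\E[W_\tau;W_\tau\ge t]$. Put $S:=\E[W_\tau^2]$. For $k<\tau$, the
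conditional fourth moment of $W_{k+1}-W_k$ is at most $CQ_k^2\le Ct^2Q_k$. If
$A\ge2$ and $W_\tau>At$, then the last increment is at least $W_\tau/2$. Hence
\[
\E[W_\tau^2;W_\tau>At]\le16(At)^{-2}\,\E\Big[\sum_{k<\tau}(W_{k+1}-W_k)^4\Big]
\le CA^{-2}S.
\]
Taking $A$ to be a large constant $A_0$, we obtain
\begin{equation}\label{over}
1+v\,\E\Big[\sum_{k<\tau}Q_k\Big]=S\le2\,\E[W_\tau^2;W_\tau\le A_0t]
\le2\int_0^{A_0t}m(s)\,ds\le Ct.
\end{equation}
Let $A\ge2$ again be arbitrary, and let $\Theta:=\sup_{s>0}s^\sigma m(s)$, where
$\sigma\le1/2$ is to be chosen. This is finite because $W_n$ has all moments.
By \eqref{over}, $S\le C\Theta t^{1-\sigma}$, so
$\E[W_\tau;W_\tau>At]\le CA^{-3}\Theta t^{-\sigma}$.

The hypothesis gives $\E[(W_n-L)^+]\le1-\kappa$. Given $\F_k$, the ratio
$W_n/W_k$ is a convex combination of copies of $W_{n-k}$. So Jensen's inequality
yields $\E[(W_n-LW_k)^+\mid\F_k]\le(1-\kappa)W_k$. Applying this at time $\tau$,
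we find that
\[
\E[(W_n-ALt)^+]\le(1-\kappa)m(t)+\E[W_\tau;W_\tau>At]
\le(1-\kappa+CA^{-3})\,\Theta t^{-\sigma}.
\]
Also
\[
m(A^2Lt)=\E\Big[W_n;\max_{k\le n}W_k\ge A^2Lt\Big]
\le\E[(W_n-ALt)^+]+m(A^2Lt)/A.
\]
If $A$ is a large constant times $1/\kappa$, then these two bounds give
$m(A^2Lt)\le(1-\kappa/2)\Theta t^{-\sigma}$. Define $\sigma$ by
$(A^2L)^\sigma=1+\kappa/2$. Then
$\Theta\le\max\{1+\kappa/2,\,(1-\kappa^2/4)\Theta\}$, so $\Theta\le2$.

Finally, $\Ph[W_n\le L]=\E[W_n;W_n\le L]$. If $\P[W>0]>0$, then by Fatou's lemma
the hypothesis holds for all large $n$ with fixed $L$ and $\kappa$. As
$\E[W_n^{1+\sigma}]=\Eh[W_n^\sigma]$, the last assertion follows on decreasing
$\sigma$.
\end{proof}

\begin{lemma}
Given $\beta$ and $B$, the following holds for all large $T$ and all
$\sigma\in(0,1]$. Suppose that
\[
b_k(\sigma)\le B\quad(k\le T),\qquad
b_k(\sigma)\le BT^{-3}\quad(T/2\le k\le T),\qquad
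r_l(\sigma)\le2l^{-10}\quad(l\ge T/2).
\]
Then {\rm(iii)} holds at $\beta$ and at some larger value.
\end{lemma}

\begin{proof}
Since $r_l\le1$, the hypotheses give
\[
\varrho:=\E[\zeta^2]\sum_{k\le T}b_k\sum_{l>T}r_{l-k}\le CB/T<1.
\]
The $r_l$ do not depend on $\beta$, and each $b_k$ is continuous in $\beta$. So
$\varrho<1$ persists when $\beta$ is increased slightly. Whenever $\varrho<1$,
\eqref{exc} gives
$\sum_{n\le N}b_n\le\sum_{n\le T}b_n+\varrho\sum_{n\le N}b_n$ for all $N$, so
that $\sum_nb_n<\infty$. By \eqref{last},
$\E[W_n^{1+\sigma}]=\Eh[W_n^\sigma]\le\sum_kb_k$.
\end{proof}

\begin{lemma}
Suppose that $h_n\le0$ for all $n$, and let $\tau\ge1$ be a stopping time.
\begin{enumerate}\itemsep0pt
\item[\rm(a)] If $\tau$ is bounded, then $\Eh[\log a_\tau]\le0$.
\item[\rm(b)] Suppose that $\pi:=\Ph[\tau\le n]>0$ and
$g:=\Eh[\log a_\tau\mid\tau\le n]\ge0$. If $j\ge1$ and $N\ge2$ are integers with
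$\pi^j\lfloor N/(jn)\rfloor\ge1$, then $jg\le2H(N)+C\log N$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Suppose that $\tau\le m$ and $\Eh[\log a_\tau]>0$. Restart $\tau$ until the
total time exceeds $n-m$. This takes at least $(n-m)/m$ runs.
Supermultiplicativity and Wald's identity give
\[
h_n\ge\frac{n-m}{m}\,\Eh[\log a_\tau]+\min_{0\le k\le m}h_k,
\]
which is positive for large $n$.

(b) Divide $[0,N]$ into $\lfloor N/(jn)\rfloor$ intervals of length $jn$ and a
remainder. At the start of each interval, attempt $j$ runs of $\tau$ in
succession, giving up as soon as one run exceeds $n$ steps. The attempts are
independent and each succeeds with probability $\pi^j$. So some attempt succeeds
with probability at least $1/2$. Let $t$ and $t'$ be the start and the end of the
first successful attempt, or put $t:=t':=N$ if there is none. Then $t'$ is a
bounded stopping time, and $\Eh[\log a_{t,t'}]\ge jg/2$. By \eqref{two} and
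\eqref{sup}, $\Eh[\log a_t]\ge-H(N)-2\log N-2$. Now apply (a) to $t'$.
\end{proof}

\begin{lemma}
The walk is fast if and only if $H(n)/\log n\to\infty$. In that case, for all
large $l$,
\[
\Ph\big[Y_l^*>H(l)\log^2l\big]\le l^{-10},\qquad
\Ph\big[Y_l\le\tfrac13H(\lfloor l/\log^2l\rfloor)\big]\le l^{-10}.
\]
\end{lemma}

\begin{proof}
If the walk is fast, then $Y_n/\log n\to\infty$ uniformly, so
$H(n)/\log n\to\infty$. Assume the latter. Markov's inequality gives
$\Ph[Y_n^*>2H(n)]\le1/2$. Restarting the walk each time $Y$ exceeds $2H(n)$, we
get
\[
\Ph\big[Y_n^*>j(2H(n)+C_0)\big]\le2^{-j}.
\]
This proves the first bound. It also gives $\Eh[(Y_n^*)^2]\le CH(n)^2$ for large
$n$. By the Paley--Zygmund inequality, $\Ph[Y_n^*\ge H(n)/2]\ge2c_1$ for some
constant $c_1>0$. By \eqref{two}, $\Ph[Y_n^*-Y_n>\log(n/c_1)]\le c_1$. So for
large $n$,
\[
\Ph[Y_n\ge y]\ge c_1,\qquad\text{where }y:=H(n)/3+\log(2/c_1).
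\]
Cut the first $l$ steps into blocks of length $n$. Call the $i$th block long if
$Y_{(i-1)n,in}\ge y$. Since $P$ contracts $\ell^\infty$, the paths whose first
long block is the $i$th contribute at most $(1-c_1)^{i-1}e^{-y}$ to any
$p_l(o,x)$. The sum over $i$ is at most $e^{-H(n)/3}/2$. So wherever
$p_l(o,x)\ge e^{-H(n)/3}$, at least half of it comes from paths with no long
block. Therefore
\[
\Ph[Y_l\le H(n)/3]\le2(1-c_1)^{\lfloor l/n\rfloor}.
\]
Take $n:=\lfloor l/\log^2l\rfloor$. This gives the second bound. It also shows
that $\max_xp_l(o,x)$ is at most the larger of $e^{-H(n)/3}$ and
$2(1-c_1)^{\lfloor l/n\rfloor}$, so the walk is fast.
\end{proof}

We now show that (iii) holds at any given $\alpha\in(0,\beta_c)$. Fix
$\alpha<\beta<\beta'<\beta_c$.

Suppose first that the walk is slow. If $v\sum_ju_j\le1$ at $\beta$, then
\eqref{L2} gives (iii) at $\alpha$. So assume that
$\eta:=v\sum_{j=1}^{j_0}u_j-1>0$ for some $j_0$. By Lemma~2 and monotonicity, it
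suffices to show that $\P[W>0]>0$ at $\beta$. We shall use only that $\eta>0$
and that $h_n\le0$ for all $n$ at $\beta$. By continuity, the latter also holds
at $\beta_c$ when $\beta_c<\infty$; this justifies the claim about slow walks in
the second remark.

Put $J_k:=\sum_{j=1}^{j_0}\|w_kP^j\|_2^2$. Since
$\E[\|w_{k+1}P^j\|_2^2\mid\F_k]=\|w_kP^{j+1}\|_2^2+vu_jQ_k$, we have
\[
\E[J_{k+1}\mid\F_k]\ge J_k+\eta Q_k.
\]
For $m>1$, let $\nu$ be the first $k$ with $\max_xw_k(x)>m$, and put
$t:=\min(\nu,n)$. For $k<t$, we have $w_kP\le m$. So for any $A$,
\[
\eta\,\E\Big[\sum_{k<t}Q_k\Big]\le\E[J_t]\le j_0\,\E\|w_t\|_2^2
\le j_0Am+j_0\,\E[\zeta^2;\zeta>A]\,\E\Big[\sum_{k<t}Q_k\Big].
\]
Taking $A$ large, we get $\E[W_t^2]\le Cm$, where $C$ depends on neither $m$ nor
$n$. Suppose that $W=0$ a.s. Then
$1=\E[W_\nu;\nu<\infty]\le(Cm\,\P[\nu<\infty])^{1/2}$. Let $\tau$ be the first
$k$ with $a_k>m$. It follows that
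\[
\Ph[\tau<\infty]\ge m\,\P[\nu<\infty]\ge1/C.
\]
So there is $c_2\in(0,1)$, not depending on $m$, with $\Ph[\tau\le n]\ge c_2$
for some $n=n(m)$. By Lemma~5, there is a constant $R$ with $H(N)\le R\log N$
for arbitrarily large $N$. For such $N$, apply Lemma~4(b) with
$j:=\lfloor\log N/(2\log(1/c_2))\rfloor$. As $g\ge\log m$, we get a bound on
$\log m$ that does not depend on $m$. This is absurd, so the slow case is done.

Suppose now that the walk is fast. Couple $\beta$ and $\beta'$, and take
$\theta$ from Lemma~1. By that lemma, \eqref{two} and \eqref{sup}, there is a
random variable $Z\ge0$ with $\Eh[Z]\le6$ such that for all $l\ge1$,
\begin{equation}\label{three}
\begin{aligned}
\log a_l'&\ge-Y_l-2\log l-Z,\\
Y_l&\ge Y_l^*-3\log l-Z,\\
\log a_l'&\ge(1+2\theta)\log a_l+2\theta Y_l-4\log l-2Z.
\end{aligned}
\end{equation}
Choose $k_0\ge30$ so that $\theta Y_k\ge11\log k$ surely for all $k\ge k_0$.
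Define the \textbf{recovery time}
\[
\tau:=\inf\{k\ge k_0:a_k\ge k^{-2}\}.
\]
On $\{\tau<\infty\}$, the last two lines of \eqref{three} give
\begin{equation}\label{gain}
\log a_\tau'\ge2\theta Y_\tau^*-11\log\tau-3Z\ge\theta Y_\tau^*-3Z.
\end{equation}
Put $Y_\infty^*:=\infty$, and define
\[
\kappa(y):=\Ph[Y_\tau^*>y],\qquad
I(y):=\Eh[\min(Y_\tau^*,y)]=\int_0^y\kappa(s)\,ds.
\]
Let $\nu$ now be the first $k$ with $Y_k>y$. This is a bounded stopping time,
and $\tau<\nu$ exactly when $Y_\tau^*\le y$. For large $y$, we have
$Y_\nu\le y+C_0$ and $\log\nu\le y$, whence $\log a_\nu'\ge-4y-Z$ by
\eqref{three}. Apply Lemma~4(a) at $\beta'$ to $\min(\tau,\nu)$. With
\eqref{gain}, this gives
\[
\theta\,\Eh[Y_\tau^*;Y_\tau^*\le y]\le4y\kappa(y)+18,
\]
so that $\theta I(y)\le5y\kappa(y)+18$. Since
$\theta Y_\tau^*\ge11\log30>36$, we have $\theta I(y)\ge36$ for large $y$. Hence
$\theta I(y)\le10y\kappa(y)$. As $\kappa$ is a.e.\ the derivative of $I$,
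integration yields, with $\gamma:=\theta/10$ and for large $y$,
\begin{equation}\label{power}
I(y)\ge cy^\gamma,\qquad \kappa(y)\ge cy^{\gamma-1}.
\end{equation}

We deduce two lower bounds for $\kappa_T:=\Ph[\tau>T]$ when $T$ is large. First,
$\kappa_T\ge\kappa(y)-\Ph[Y_T^*>y]$. Take $y:=H(T)\log^2T$ and recall that
$H(T)\le C_0T$. Then Lemma~5 and \eqref{power} give
\begin{equation}\label{A}
\kappa_T\ge c\big(H(T)\log^2T\big)^{\gamma-1}\ge1/T.
\end{equation}
Second, put $R(x):=\inf_{l\ge x}H(l)/\log l$, which increases to $\infty$. We
claim that
\begin{equation}\label{B}
\kappa_T\ge c\,R(T^4)^{-1/(1+\gamma)}.
\end{equation}
We may assume that $\kappa_T$ is less than a small constant. With
$y:=1/\kappa_T$, it follows from \eqref{gain} and \eqref{power} that
\[
g:=\Eh[\log a_\tau'\mid\tau\le T]\ge\theta\big(I(y)-y\kappa_T\big)-36
\ge c\kappa_T^{-\gamma}.
\]
Given $N\ge T^4$, let $j:=\lceil\log N/(10\kappa_T)\rceil$. Then
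$(1-\kappa_T)^j\ge e^{-1}N^{-1/5}$, while $jT\le CN^{1/2}\log N$ by \eqref{A}.
So Lemma~4(b) applies at $\beta'$ and gives
$\kappa_T^{-1-\gamma}\le CH(N)/\log N$. Taking the infimum over $N$ proves
\eqref{B}.

Write $R_T:=R(T/\log^3T)$. There are arbitrarily large $T$ for which
\begin{equation}\label{scale}
\kappa_T\ge R_T^{-1+\gamma/5}.
\end{equation}
Indeed, if $R(n^8)\le R(n)^{1+\gamma/2}$ for arbitrarily large $n$, use \eqref{B}
with $T:=n^2$. If not, iteration gives $\log R(n)\ge c(\log n)^c$ for large $n$,
so that $\log n=H(n)^{o(1)}$. By subadditivity, $H(l)\ge H(T)/(2\log^3T)$ for
$l\ge T/\log^3T$. Hence $R_T\ge H(T)^{1-o(1)}$, and \eqref{scale} follows from
\eqref{A}.

Take a large $T$ satisfying \eqref{scale}, and let $\kappa$ denote the
right-hand side of \eqref{scale}. On $\{\tau>T\}$, we have $a_k<k^{-2}$ for
$k_0\le k\le T$. So \eqref{last} gives
\[
\Eh[W_T;\tau>T]\le\sum_{k<k_0}\Eh[a_k]+\sum_{k\ge k_0}k^{-2}\le C.
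\]
Therefore $\Ph[W_T\le2C/\kappa]\ge\kappa/2$. Lemma~2 provides
$\sigma\ge c\kappa/\log(1/\kappa)$ with $\Eh[a_k^{\sigma/2}]\le3$ for all
$k\le T$. The point of \eqref{scale} is that $\sigma R_T\to\infty$ along our
sequence of $T$. By Lemma~5, for each fixed $\varepsilon\in(0,1]$ and for $T$
large enough,
\begin{equation}\label{r}
r_l(\varepsilon\sigma)\le l^{-10}+l^{-\varepsilon\sigma R_T/6}\le2l^{-10}
\qquad(l\ge T/2).
\end{equation}

To finish, couple $\alpha$ and $\beta$, and mark with a tilde what refers to
$\alpha$. Let $\tilde\theta$ be the exponent that Lemma~1 gives for this pair.
Then $X_k:=(\tilde a_k/a_k)^{1/2}(\tilde a_ke^{Y_k})^{\tilde\theta}$ has mean at
most $1$, and
\[
\tilde a_k^{\,1+2\tilde\theta}=X_k^2\,a_k\,e^{-2\tilde\theta Y_k}.
\]
Raise this to the power $\sigma/6$ and use H\"older's inequality with three
equal exponents. With $\tilde\sigma:=(1+2\tilde\theta)\sigma/6$, we obtain
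\[
\tilde b_k(\tilde\sigma)\le3^{1/3}\,r_k(\tilde\theta\sigma)^{1/3}\qquad(k\le T).
\]
By \eqref{r}, the hypotheses of Lemma~3 hold at $\alpha$ with exponent
$\tilde\sigma$ and a constant $B$ that does not depend on $T$. Thus (iii) holds
at $\alpha$, and the five conditions are equivalent.

We turn to the critical point. Let the walk be fast. Then $\sum_ju_j<\infty$, so
$\beta_c>0$ by \eqref{L2}. Suppose that $\beta>0$ and $\P[W>0]>0$. We shall
verify the hypotheses of Lemma~3 at $\beta$ itself. Then (iii) holds at a larger
value, so $\beta<\beta_c$, as required. By Lemma~2, fix $\sigma\in(0,1)$ with
$\Eh[\sup_nW_n^\sigma]<\infty$. In particular, $b_k(\sigma)\le C$ for all $k$.

A second path, sampled according to the same weights, soon leaves the spine for
good. To see this, note that \eqref{over} gives, for $t>1$,
\[
\Eh\Big[\sum_{k\ge1}a_k\one_{\{\max_{j<k}W_j<t\}}\Big]
=\E[\zeta^2]\sum_{k\ge1}\E\Big[Q_{k-1};\max_{j<k}W_j<t\Big]\le Ct.
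\]
Moreover, $\sup_nW_n<\infty$ $\Ph$-a.s.\ and
$\Ph[W_n\le\varepsilon]\le\varepsilon$. Hence by \eqref{last},
\begin{equation}\label{leave}
\lim_{u\to\infty}\ \sup_n\ \Eh\Big[W_n^{-1}\sum_{u<k\le n}a_k\Lambda_{k,n}\Big]=0.
\end{equation}
The expectation here is the probability that the second path meets the spine
after time $u$.

Next, we show that for every $D>0$ there are arbitrarily large $s$ with
\begin{equation}\label{good}
\Ph[a_s\le s^{-D}]\ge1/3.
\end{equation}
Take a large $s$ for which \eqref{good} fails. Let $U$ equal $\xi_s$ if
$a_s>s^{-D}$, and a dummy symbol otherwise. Given $\F_s$, the variable $U$ takes
at most $1+s^DW_s$ values. So its conditional entropy given $\F_s$ is at most
$D\log s+C$. Cut $(0,s/2]$ into blocks of length $\ell:=\lfloor\sqrt s\rfloor$.
By the chain rule for mutual information, some block $(t,t+\ell]$ has
\[
\mathrm I\big(\xi_{t+1},\dots,\xi_{t+\ell}\,;\,U\bigm|\mathcal H\big)=o(1)
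\quad\text{as }s\to\infty,
\]
where $\mathcal H$ is generated by $\F_s$ and $\xi_0,\dots,\xi_t$. Let $\xi'$ be
a conditionally independent copy of $\xi$ given $\mathcal H$. Let $\xi''$ be a
conditionally independent copy given $\mathcal H$ and $U$. By Pinsker's
inequality, the laws of $(\xi,\xi')$ and $(\xi,\xi'')$ restricted to the block
are at total variation distance $o(1)$. By \eqref{leave}, applied from time $t$,
the path $\xi'$ avoids $\xi$ during $(t+\ell/2,t+\ell]$ with probability
$1-o(1)$. Hence so does $\xi''$.

When $a_s>s^{-D}$, the path $\xi''$ is chosen among the paths from $(t,\xi_t)$ to
$(s,\xi_s)$ with probability proportional to its weight. So with probability at
least $2/3-o(1)$, the paths that avoid the spine during $(t+\ell/2,t+\ell]$ carry
at least half of $a_{t,s}$. That is,
\[
a_{t,s}\le2\sum_{t\le k\le t+\ell/2}\ \sum_{t+\ell<l\le s}
a_{t,k}\Gamma_{k,l}\,a_{l,s}.
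\]
By \eqref{exc}, the right-hand side has $\sigma$th moment at most
$Cs^2\sup_{l\ge\ell/2}r_l(\sigma)$. Since the walk is fast, this decays faster
than every power of $s$. Therefore $\Ph[a_{t,s}\le s^{-D}]\ge2/3-o(1)$, and
\eqref{good} holds with $s-t\ge s/2$ in place of $s$.

Now take $D:=18/\sigma$ and a large $s$ satisfying \eqref{good}. Put $T:=s^2$.
For $T/2\le n\le T$, let $M:=\lfloor n/s\rfloor$. For $1\le i\le M$, call the
$i$th block of a path good if $K_{(i-1)s,is}(x_{(i-1)s},x_{is})\le s^{-D}$. By
\eqref{good}, the paths with no good block have expected total weight at most
$(2/3)^M$ under $\P$. So the $\Ph$-probability that they carry half or more of
$a_n$ is at most $2(2/3)^M$. Outside that event,
\[
a_n\le2s^{-D}\sum_{i=1}^M W_{(i-1)s}\,V_{is},\qquad\text{where }
V_l:=\sum_yK_{l,n}(y,\xi_n).
\]
Split the paths counted in $V_l$ at their first meeting with the spine. This
writes $V_l=\sum_{k=l}^n\Lambda_k'\,a_{k,n}$, where $\Lambda'_k$ is
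$\G_k$-measurable. Double stochasticity gives $\Eh[\Lambda_k']\le\E[\zeta^2]$.
Hence $\Eh[V_l^\sigma]\le Cn$. By the Cauchy--Schwarz inequality,
\[
b_n(\sigma/2)\le C(2/3)^{M/2}+Cs^{-D\sigma/2}M\sqrt n\le CT^{-3}.
\]
The other two hypotheses of Lemma~3 hold with exponent $\sigma/2$ because
$b_k(\sigma)\le C$ and the walk is fast. This proves that $W=0$ a.s.\ at
$\beta_c$.

Finally, suppose that the walk has positive entropy, so that
$\lim\Eh[Y_n]/n>0$. By Lemma~5, the walk is fast. At $\beta=0$, we have $W=1$ and
$h_n=-\Eh[Y_n]$, so let $\beta>0$. The limit of $h_n/n$ exists by
superadditivity. If (i) holds, then $\beta<\beta_c$ by what we have just proved.
Choose $\beta'\in(\beta,\beta_c)$. Lemma~1 and Jensen's inequality give
\[
(1+2\theta)h_n+2\theta\,\Eh[Y_n]\le h_n'\le0,
\]
whence $\lim h_n/n<0$. Conversely, if this limit is negative, then $a_n$ decays
exponentially $\Ph$-a.s.\ by the subadditive ergodic theorem of Kingman (1973).
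Choose $A$ with $\Ph[\sum_ka_k\le A]\ge1/2$. By \eqref{last},
$\Eh[W_n;\sum_ka_k\le A]\le A$, so $\Ph[W_n\le4A]\ge1/4$ for all $n$. Lemma~2 now
gives (iii), and hence (i).\qed

\bigskip
\begin{center}\textbf{REFERENCES}\end{center}
{\small\frenchspacing\parindent0pt\parskip2pt
\everypar{\hangindent0.8cm\hangafter1}

\textsc{Biggins, J. D.} (1977). Martingale convergence in the branching random
walk. \emph{J. Appl. Probab.} \textbf{14}, 25--37.

\textsc{Birkner, M.} (2004). A condition for weak disorder for directed polymers
in random environment. \emph{Electron. Comm. Probab.} \textbf{9}, 22--25.

\textsc{Carmona, P.} and \textsc{Hu, Y.} (2006). Strong disorder implies strong
localization for directed polymers in a random environment. \emph{ALEA}
\textbf{2}, 217--229.

\textsc{Comets, F.} and \textsc{Vargas, V.} (2006). Majorizing multiplicative
cascades for directed polymers in random media. \emph{ALEA} \textbf{2},
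267--277.

\textsc{Comets, F.} and \textsc{Yoshida, N.} (2006). Directed polymers in random
environment are diffusive at weak disorder. \emph{Ann. Probab.} \textbf{34},
1746--1770.

\textsc{Cosco, C., Seroussi, I.} and \textsc{Zeitouni, O.} (2021). Directed
polymers on infinite graphs. \emph{Comm. Math. Phys.} \textbf{386}, 395--432.

\textsc{Derrida, B., Giacomin, G., Lacoin, H.} and \textsc{Toninelli, F. L.}
(2009). Fractional moment bounds and disorder relevance for pinning models.
\emph{Comm. Math. Phys.} \textbf{287}, 867--887.

\textsc{Junk, S.} (2022). New characterization of the weak disorder phase of
directed polymers in bounded random environments. \emph{Comm. Math. Phys.}
\textbf{389}, 1087--1097.

\textsc{Junk, S.} and \textsc{Lacoin, H.} (2024). Strong disorder and very
strong disorder are equivalent for directed polymers. arXiv:2402.02562.

\textsc{Junk, S.} and \textsc{Lacoin, H.} (2025a). The tail distribution of the
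partition function for directed polymers in the weak disorder phase.
\emph{Comm. Math. Phys.} \textbf{406}; arXiv:2405.04335.

\textsc{Junk, S.} and \textsc{Lacoin, H.} (2025b). Coincidence of critical
points for directed polymers for general environments and random walks.
arXiv:2502.04113.

\textsc{Kahane, J.-P.} and \textsc{Peyri\`ere, J.} (1976). Sur certaines
martingales de Benoit Mandelbrot. \emph{Adv. in Math.} \textbf{22}, 131--145.

\textsc{Kaimanovich, V. A.} and \textsc{Vershik, A. M.} (1983). Random walks on
discrete groups: boundary and entropy. \emph{Ann. Probab.} \textbf{11},
457--490.

\textsc{Kingman, J. F. C.} (1973). Subadditive ergodic theory.
\emph{Ann. Probab.} \textbf{1}, 883--909.

\textsc{Lyons, R.} (1997). A simple path to Biggins' martingale convergence for
branching random walk. In \emph{Classical and Modern Branching Processes},
217--221. Springer, New York.

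\textsc{Lyons, R., Pemantle, R.} and \textsc{Peres, Y.} (1995). Conceptual
proofs of $L\log L$ criteria for mean behavior of branching processes.
\emph{Ann. Probab.} \textbf{23}, 1125--1138.

\textsc{Strassen, V.} (1965). The existence of probability measures with given
marginals. \emph{Ann. Math. Statist.} \textbf{36}, 423--439.

\textsc{Woess, W.} (2000). \emph{Random Walks on Infinite Graphs and Groups}.
Cambridge University Press, Cambridge.

}
\end{document}
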